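\documentclass[a4paper,11pt]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage{amssymb}

\title{An infinite tower of number fields of root discriminant below 65.2}
\author{Claude}
\date{Autonomous unpublished manuscript}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\hh}{H}
\DeclareMathOperator{\Cl}{Cl}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\gL}{\Lambda}
\newcommand{\vphi}{\varphi}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}{Proposition}
\newtheorem*{cor*}{Corollary}

\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem{remark}{Remark}

\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
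We construct infinite towers of totally complex number fields of root
discriminant less than $65.2$, and of totally real number fields of root
discriminant less than $616.7$. This improves the upper bounds $78.427$
and $857.567$ of Hajir, Maire and Ramakrishna for Martinet's constants.

The towers are wildly ramified. They are shown to be infinite by an
inequality of Golod--Shafarevich type that counts identities among
relations, and in which the reciprocity law takes the role of the
identity defining a hyperpotential.
\end{abstract}

\maketitle

\section{Introduction}

The root discriminant of a number field $L$ is
$\rd(L)=|\disc L|^{1/[L:\bQ]}$. Martinet's constants $\alpha_{\bC}$ and
$\alpha_{\bR}$ are the lower limits of $\rd(L)$ as $L$ runs over the
totally complex and the totally real number fields, respectively.
The best lower bounds for them are analytic. Under the generalized Riemann
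hypothesis they read $\alpha_{\bC} > 44.7$ and $\alpha_{\bR} > 215.3$,
see Odlyzko's survey~\cite{Odlyzko90}.

Upper bounds come from infinite towers, whose existence is due to Golod
and Shafarevich~\cite{GS64}. Martinet~\cite{Martinet78} used unramified
towers to prove that $\alpha_{\bC}<92.4$ and $\alpha_{\bR}<1058.6$.
Hajir and Maire~\cite{HM01,HM02} allowed tame ramification and reached
$82.2$ and $954.3$. The best earlier bounds known to us are
\[
\alpha_{\bC} \leq 78.427, \qquad \alpha_{\bR} \leq 857.567,
\]
obtained by Hajir, Maire and Ramakrishna~\cite{HMR21} by restricting the
order of tame inertia.

It has long been asked whether the first constant can be brought down to
$\sqrt{5460} \approx 73.89$. This would follow if the 2-class field tower
of $\bQ(\sqrt{-5460})$, singled out by Odlyzko and Martinet, were
infinite, but Boston and Wang~\cite{BostonWang} found strong evidence that
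it is finite. In this note we show that $\alpha_{\bC}$ lies well below
$\sqrt{5460}$, and we lower the bound for $\alpha_{\bR}$ by more than a
quarter. The proofs are unconditional and need no computer.

The improvement comes from the prime 2. A place of norm 2 can contribute
two generators to a Galois group at a small cost in discriminant.
The difficulty is that bounding wild ramification takes many relations,
too many for the usual form of the Golod--Shafarevich inequality in our
examples. However, these relations satisfy many identities, and we prove an
inequality in which the identities count in our favor.

\subsection{Hyperpotentials and reciprocity}

The starting point is an idea from the theory of quivers with potentials.
Ladkani~\cite{Ladkani14} calls a family $(\rho_\alpha)$ of elements of a
completed path algebra, indexed by the arrows, a \emph{hyperpotential} if
$\rho_\alpha$ runs in the direction opposite to $\alpha$ and
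\begin{equation} \label{e:hyper}
\sum_\alpha [\alpha,\rho_\alpha]=0 .
\end{equation}
His observation is that the homological constructions attached to a
potential depend only on this identity, which they record by a further free
generator in the next homological degree. They are therefore available in
positive characteristic, where a potential may not exist.

A similar identity occurs in arithmetic. Consider the maximal 2-extension
of a number field unramified outside a finite set of places, and expand the
local relations of its Galois group in noncommuting variables over $\bF_2$.
At a place $v$ of norm congruent to $1$ modulo $4$ the quadratic part of
the relation is $[X_v,Y_v]$, where $X_v$ represents inertia and $Y_v$
Frobenius. At the other places it is a sum of commutators and squares.
Hilbert's reciprocity law says that all these quadratic parts add up to
zero. Up to the squares, this is~\eqref{e:hyper} with inertia in place of
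$\alpha$ and Frobenius in place of $\rho_\alpha$.

Reciprocity is normally used to delete one local relation, and the local
identities involving that relation are then lost. Instead, we keep every
relation and record reciprocity by a further generator, as one does for a
hyperpotential. The feature of~\eqref{e:hyper} that we need is that it is a
linear relation whose coefficients generate the augmentation ideal. Over
the group algebra of a finite 2-group such a relation generates a module
that is free up to its socle (Lemma~\ref{l:identity}), and this allows the
global and the local identities to be counted together.

To state the result, let $I_D$ denote the augmentation ideal of the group
algebra $\bF_2[D]$ of a finite 2-group $D$, and let
\[
H_D(t)=\sum_{n\geq 0} \dim (I_D^n/I_D^{n+1})\, t^n .
\]

\begin{defn*}
Let $k$ be a number field and let $S$ be a finite set of places of $k$
containing the archimedean places and those above 2. A \emph{local datum}
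is a family $E=(E_v)_{v \in S}$ of finite Galois 2-extensions $E_v/k_v$.
We write $D_v=\Gal(E_v/k_v)$.

The \emph{tower} $k_E$ of $E$ is the maximal pro-2 extension of $k$ which
is unramified outside $S$ and whose completions above $v$ embed in $E_v$
over $k_v$, for each $v \in S$.
\end{defn*}

Thus a real place $v$ stays real in $k_E$ if $E_v=\bR$, and may become
complex if $E_v=\bC$. We denote by $\Cl_S(k)$ the class group of the ring of
$S$-integers of $k$.

\begin{prop} \label{p:GS}
Let $E$ be a local datum and assume that $\Cl_S(k)$ has odd order. If
\begin{equation} \label{e:crit}
\sum_{v \in S} \frac{1}{H_{D_v}(t)} \leq (1-t)\bigl(|S|-1-t\bigr)
\end{equation}
for some real number $0<t<1$, then the extension $k_E/k$ is infinite.
\end{prop}

The groups $D_v$ are not required to embed in $\Gal(k_E/k)$. For this
reason the criterion involves no units, ray class groups or residue
symbols.

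\subsection{Local extensions}

To apply Proposition~\ref{p:GS} we need local extensions with a large
Hilbert series and a small different. For a finite Galois 2-extension
$L/\bQ_p$ let $\delta(L)$ be the valuation of its different, normalized so
that $p$ has valuation 1, and write $H_L$ for $H_{\Gal(L/\bQ_p)}$. Set
\[
\omega(t)=\frac{1-t^{16}}{1-t}, \qquad
\pi_m(t)=(1+t)(1+t^2)\cdots(1+t^m).
\]

\begin{prop} \label{p:local}
\leavevmode
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item \label{it:tame}
For any odd prime $p$ and $b \in \{1,2\}$ there is a finite Galois
2-extension $T_{p,b}$ of $\bQ_p$ with
\[
H_{T_{p,b}}=\omega\,\pi_b, \qquad \delta(T_{p,b})=1-2^{-b}.
\]

\item \label{it:wild}
For any $2 \leq m \leq 16$ and $b \in \{1,2\}$ there is a finite Galois
2-extension $W_{m,b}$ of $\bQ_2$, containing $\sqrt{-1}$, with
\[
H_{W_{m,b}}=\omega\,\pi_m\,\pi_b, \qquad
\delta(W_{m,b})=3-2^{-b}-2^{1-m-b}.
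\]
\end{enumerate}
\end{prop}

\subsection{The examples}

In the next statement, $S$ consists of the archimedean places and the
listed finite places. Each of the latter has completion $\bQ_p$, and the
local extensions may be assigned to the places above $p$ in any order.

\begin{prop} \label{p:towers}
The tower $k_E$ is infinite in each of the following cases.
\begin{enumerate}
\renewcommand{\theenumi}{\alph{enumi}}
\item \label{it:complex}
Let $k$ be the cyclic cubic field of conductor $31$. Take $\bC$ at the
three real places and $W_{4,2}$, $W_{4,2}$, $W_{5,2}$ at the three places
above $2$. Every number field $L \subset k_E$ satisfies
\[
\rd(L) \leq \bigl(31^2 \cdot 2^{523/64}\bigr)^{1/3} < 65.2 .
\]

\item \label{it:real}
Let $k=\bQ(\sqrt{241})$. Take $\bR$ at the two real places,
$W_{2,2}$, $W_{4,2}$ above $2$, $T_{3,2}$, $T_{3,2}$ above $3$ and
$T_{5,1}$, $T_{5,2}$ above $5$. Every number field $L \subset k_E$ is
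totally real and satisfies
\[
\rd(L) \leq
\bigl(241 \cdot 2^{171/32} \cdot 3^{3/2} \cdot 5^{5/4}\bigr)^{1/2} < 616.7 .
\]

\item \label{it:rational}
Let $k=\bQ$. Take $\bC$, $W_{4,1}$, $T_{3,2}$, $T_{5,1}$, $T_{7,1}$ at the
places $\infty$, $2$, $3$, $5$, $7$. Every number field $L \subset k_E$
satisfies
\[
\rd(L) \leq 2^{39/16} \cdot 3^{3/4} \cdot 35^{1/2} < 73.1 .
\]
\end{enumerate}
\end{prop}

\begin{cor*}
Martinet's constants satisfy $\alpha_{\bC}<65.2$ and $\alpha_{\bR}<616.7$.
\end{cor*}

\subsection{Remarks}

\begin{remark}
The 2-class field tower of $\bQ(\sqrt{-5460})$ is a Galois pro-2 extension
of $\bQ$. Part~\eqref{it:rational} of Proposition~\ref{p:towers} shows that
its root discriminant can be beaten by an infinite extension of the same
kind. We do not decide whether that particular tower is finite, and the
exact values of $\alpha_{\bC}$ and $\alpha_{\bR}$ remain unknown. Our base
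fields were chosen by hand, so a systematic application
of~\eqref{e:crit} to tables of fields may give better bounds.
\end{remark}

\begin{remark}
In part~\eqref{it:complex}, the left-hand side of~\eqref{e:crit} minus the
right-hand side has the expansion
\[
1-6t+11t^2-9t^3+\cdots .
\]
The first terms correspond to six generators and eleven quadratic
relations. Since $11>6^2/4$, they do not suffice, and the negative terms
of higher degree, which come from identities, are essential. So is the way
we use reciprocity. Deleting the relation at a real place would save
$t^2/(1+t)$ in place of $t^2$. At the value of $t$ used below this is a
loss of more than $0.03$, whereas~\eqref{e:crit} holds with a margin of
less than $0.001$.
\end{remark}

\begin{remark}
Several ingredients come from earlier work. Presenting Galois groups by
local relations is due to Shafarevich and Koch, see~\cite{Koch02}.
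Counting dimensions modulo powers of the augmentation ideal is the standard
proof of the Golod--Shafarevich inequality, see~\cite{Ershov12}.
Towers with bounded wild ramification were introduced by Hajir and
Maire~\cite{HMwild}, and cutting a tower by further local relations is the
method of~\cite{HMR21}. For algebras defined by a potential, the
identity~\eqref{e:hyper} was used to sharpen the Golod--Shafarevich
inequality by Iyudu and Smoktunowicz~\cite{IyuduSmoktunowicz} and by Iyudu
and Shkarin~\cite{IyuduShkarin}. They control the identity by comparison with a
generic potential. That is not possible for Galois groups, and we use the
Hopf algebra structure instead.

Towers with prescribed local behavior also underlie the recent lower
bounds in the unit distance problem. To our recollection, Hilbert series
of local groups occur in some refinements of those bounds, and we claim no
priority for that device.
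\end{remark}

\section{The proofs}

\subsection{Hilbert series of modules over group algebras}

Throughout, $t$ is a real number with $0<t<1$. Vector spaces are over
$\bF_2$, and in this subsection they are finite-dimensional. For a space
$X$ with a filtration $X=X_0 \supseteq X_1 \supseteq \cdots$ ending in
zero, set
\begin{equation} \label{e:hilb}
H_X=\sum_{n \geq 0} \dim (X_n/X_{n+1})\,t^n
=(1-t)\sum_{n \geq 0} \dim (X/X_{n+1})\,t^n .
\end{equation}
The second expression shows that $H_Y \leq H_X$ whenever there is a linear
surjection $X \to Y$ mapping each $X_n$ into $Y_n$. With the usual
filtration on a tensor product, $H_{X \otimes Y}=H_X H_Y$.
Unless stated otherwise, a module over a finite 2-group is a left module,
filtered by the powers of the augmentation ideal. In particular, the module
$I_D$ has series $(H_D-1)/t$.

Fix a finite 2-group $G$ and write $\gL=\bF_2[G]$ and $I=I_G$.
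The first lemma will account for the local identities. It holds for
an arbitrary homomorphism.

\begin{lemma} \label{l:induce}
Let $\vphi \colon D \to G$ be a homomorphism of finite 2-groups, let $M$ be
an $\bF_2[D]$-module and let $Y=\gL \otimes_{\bF_2[D]} M$. Then
$H_Y/H_G \geq H_M/H_D$.
\end{lemma}
\begin{proof}
Filter $X=\gL \otimes M$ by $X_n=\sum_{i+j=n} I^i \otimes I_D^j M$, and
let $g \in D$ act by $g(a \otimes x)=a\vphi(g)^{-1} \otimes gx$. Since
\[
(g-1)(a \otimes x)=a\bigl(\vphi(g)^{-1}-1\bigr) \otimes gx
+ a \otimes (g-1)x ,
\]
we have $I_D X_n \subseteq X_{n+1}$. The quotient $X/I_D X$ is $Y$, and the
image of $X_n$ in it is $I^nY$, because $\vphi(I_D) \subseteq I$. Hence
there is a linear section $s \colon Y \to X$ with $s(I^nY) \subseteq X_n$
for all $n$. The map
\[
\bF_2[D] \otimes Y \to X, \qquad c \otimes y \mapsto c\,s(y)
\]
respects the filtrations, and it is surjective by Nakayama's lemma, as
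$I_D$ is nilpotent. Therefore $H_G H_M=H_X \leq H_D H_Y$.
\end{proof}

For a submodule $A$ of a free $\gL$-module $P$ of finite rank, set
\begin{equation} \label{e:sigma}
\sigma(A)=H_P-H_{P/A}
=(1-t)\sum_{n \geq 0} \dim \frac{A+I^{n+1}P}{I^{n+1}P}\; t^n .
\end{equation}

\begin{lemma} \label{l:sub}
Let $J \colon P \to P'$ be a homomorphism of free $\gL$-modules and let
$Z \subseteq A \subseteq P$ be submodules with $J(Z)=0$. Then
$\sigma(J(A)) \leq \sigma(A)-\sigma(Z)$.
\end{lemma}
\begin{proof}
For each $n$, the induced map $P/I^{n+1}P \to P'/I^{n+1}P'$ sends the image
of $A$ onto that of $J(A)$ and annihilates the image of $Z$. Compare
dimensions and use~\eqref{e:sigma}.
\end{proof}

The next lemma measures an identity whose coefficients generate $I$. Let
$\ell$ be the largest integer such that $I^\ell \neq 0$.

\begin{lemma} \label{l:identity}
Let $P=\gL^r$ and let $z \in IP$ be an element whose coordinates span
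$I/I^2$. Then $\sigma(\gL z) \geq t\,(H_G-t^\ell)$.
\end{lemma}
\begin{proof}
The graded algebra $\gr \gL=\bigoplus_n I^n/I^{n+1}$ is generated in
degree 1. It is a restricted enveloping algebra~\cite{Quillen68}, and in
particular a finite-dimensional Hopf algebra. In such an algebra the
elements annihilated by right multiplication by the augmentation ideal
form a one-dimensional space~\cite{LarsonSweedler69}. Here this space
contains $I^\ell$, so it equals $I^\ell$.

It follows that if $j<\ell$ and $a \in I^j \setminus I^{j+1}$, then
$az_i \notin I^{j+2}$ for some coordinate $z_i$ of $z$. Consequently, for
every $n$ the kernel of
\[
\gL \to P/I^{n+1}P, \qquad a \mapsto az
\]
is contained in $I^{\min(n,\ell)}$. Writing $h_j=\dim I^j/I^{j+1}$, so that
$h_\ell=1$, we obtain
\[
\sigma(\gL z) \geq (1-t)\sum_{n \geq 0} t^n \sum_{j<\min(n,\ell)} h_j
=\sum_{j<\ell} h_j t^{j+1}=t\,(H_G-t^\ell). \qedhere
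\]
\end{proof}

We also need the Fox calculus. Let $F$ be a free pro-2 group with basis
$x_1,\dots,x_d$. Any $w \in F$ has a unique expression
$w-1=\sum_j (\partial_j w)(x_j-1)$ in $\bF_2[[F]]$. Given a continuous
homomorphism $F \to G$ with kernel $N$, let $\nabla w \in \gL^d$ be the
image of $(\partial_1 w,\dots,\partial_d w)$. The restriction of $\nabla$ to
$N$ is a continuous homomorphism, and $\nabla(gwg^{-1})=g\,\nabla w$ for
$w \in N$ and $g \in F$. If $F \to G$ is onto, there is an exact sequence
of $\gL$-modules
\begin{equation} \label{e:fox}
0 \to \nabla N \to \gL^d \to I \to 0,
\end{equation}
in which the $j$-th basis vector is sent to the image of $x_j-1$.

\subsection{Local relations and the reciprocity identity}
\label{sec:recip}

Let $k$ and $S$ be as in Proposition~\ref{p:GS}. Let $\Gamma$ be the Galois
group of the maximal pro-2 extension of $k$ unramified outside $S$. For
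$v \in S$ let $\Gamma_v$ be the Galois group of the maximal pro-2 extension
of $k_v$, and fix a decomposition homomorphism $\Gamma_v \to \Gamma$.
Cohomology is taken with coefficients in $\bF_2$. We use the following
standard results, see~\cite[\S3.9, \S7.5, \S8.3]{NSW08}
or~\cite[Ch.~10, 11]{Koch02}.

\begin{enumerate}
\renewcommand{\theenumi}{\roman{enumi}}
\item \label{it:dem}
The minimal number of generators of $\Gamma_v$ is
$d_v=\dim k_v^\times/k_v^{\times 2}$. It equals $0$, $1$, $2$ or
$2+[k_v:\bQ_2]$ according as $v$ is complex, real, of odd residue
characteristic or above~2. If $v$ is not complex, then
$\hh^2(\Gamma_v) \simeq \bF_2$, and the cup product on $\hh^1(\Gamma_v)$ is
the Hilbert symbol, which is non-degenerate.

\item \label{it:global}
Since $\Cl_S(k)$ has odd order, the map
$\hh^2(\Gamma) \to \bigoplus_{v \in S} \hh^2(\Gamma_v)$ is injective. By the
reciprocity law, the components of any element of its image add up to zero
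in $\bF_2$.

\item \label{it:trans}
For a minimal presentation $F/R$ of a finitely generated pro-2 group,
transgression identifies $\hh^2(F/R)$ with the dual of $R/R^2[R,F]$,
compatibly with maps of presentations. If $(\chi_i)$ is dual to a basis
$(x_i)$ of $F$, then any $r \in R$ satisfies
\[
r-1 \equiv \sum_{i,j} \langle \chi_i \cup \chi_j, r \rangle\,(x_i-1)(x_j-1)
\]
modulo the third power of the augmentation ideal.
\end{enumerate}

Since $\Cl_S(k)$ has odd order, Kummer theory identifies $\hh^1(\Gamma)$
with the group of $S$-units modulo squares, which has dimension $|S|$.
Choose minimal presentations $\Gamma=F/R$ and $\Gamma_v=F_v/R_v$, and lift
the maps $\Gamma_v \to \Gamma$ to homomorphisms $\psi_v \colon F_v \to F$.
Then $F$ has rank $|S|$, and~\eqref{it:dem} gives
\begin{equation} \label{e:count}
\sum_{v \in S} d_v=2|S| .
\end{equation}
By~\eqref{it:dem} and~\eqref{it:trans}, each $R_v$ is generated as a closed
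normal subgroup by one element $r_v$, with $r_v=1$ for complex $v$.
In view of~\eqref{it:trans}, the first statement in~\eqref{it:global} says
that the elements $\psi_v(r_v)$ generate $R$ as a closed normal subgroup,
and the second says that
\begin{equation} \label{e:recip}
\prod_{v \in S} \psi_v(r_v) \in R^2[R,F].
\end{equation}

Now let $G$ be a finite quotient of $\Gamma$. The maps $F \to G$ and
$F_v \to F \to G$ give Fox gradients $\nabla \colon F \to \gL^{|S|}$ and
$\nabla_v \colon F_v \to \gL^{d_v}$. By the chain rule there are
$\gL$-linear maps $J_v \colon \gL^{d_v} \to \gL^{|S|}$ with
$J_v \nabla_v=\nabla \psi_v$. Let
\[
J \colon P=\bigoplus_{v \in S} \gL^{d_v} \to \gL^{|S|}
\]
be their sum. The following is the exact form of the analogue
of~\eqref{e:hyper}.

\begin{lemma} \label{l:recip}
There are elements $u_v \in 1+I$ such that
$z=(u_v \nabla_v r_v)_{v \in S}$ satisfies $J(z)=0$. The coordinates of $z$
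lie in $I$ and span $I/I^2$.
\end{lemma}
\begin{proof}
The module $\nabla R$ is generated by the elements $\nabla\psi_v(r_v)$, and
$\nabla$ maps $R^2[R,F]$ into $I \cdot \nabla R$. Applying $\nabla$
to~\eqref{e:recip} therefore gives
$\sum_v u_v \nabla \psi_v(r_v)=0$ with $u_v \in 1+I$, that is, $J(z)=0$.

Let $v$ be a place in $S$ which is not complex, and let
$g_1,\dots,g_{d_v} \in G$ be the images of the basis of $F_v$.
By~\eqref{it:trans}, the $j$-th coordinate of $u_v\nabla_v r_v$ is congruent
to $\sum_i c_{ij}(g_i-1)$ modulo $I^2$, where $(c_{ij})$ is the matrix of
the Hilbert symbol. This matrix is invertible. Hence the coordinates of $z$
span the subspace of $I/I^2 \simeq G/G^2[G,G]$ generated by the images of
the groups $\Gamma_v$.

If this subspace were proper, there would be a quadratic extension of $k$
unramified outside $S$ and split at all the places of $S$. By class field
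theory $\Cl_S(k)$ would then have even order, contrary to our assumption.
\end{proof}

\subsection{Proof of Proposition~\ref{p:GS}}

Assume that $G=\Gal(k_E/k)$ is finite. We keep the notation of
Section~\ref{sec:recip} and show that~\eqref{e:crit} fails for every
$0<t<1$.

Let $N$ and $N_v$ be the kernels of $F \to G$ and $F_v \to D_v$.
By definition, $G$ is the quotient of $\Gamma$ by the closed normal subgroup
generated by the images of the kernels of $\Gamma_v \to D_v$. In particular
$F_v \to G$ factors through $D_v$. Since $r_v \in N_v$ and the
$\psi_v(r_v)$ normally generate $R$, the group $N$ is the closed normal
subgroup generated by the $\psi_v(N_v)$.

Let $A_v \subseteq \gL^{d_v}$ be the submodule generated by $\nabla_v N_v$
and let $A=\bigoplus_v A_v \subseteq P$. Then $J(A)=\nabla N$, so
by~\eqref{e:fox}
\begin{equation} \label{e:JA}
\sigma(J(A))=|S|\,H_G-\frac{H_G-1}{t} .
\end{equation}
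Next, take the sequence~\eqref{e:fox} for the surjection $F_v \to D_v$ and
tensor it with $\gL$ over $\bF_2[D_v]$. This gives
$\gL^{d_v}/A_v \simeq \gL \otimes_{\bF_2[D_v]} I_{D_v}$, and
Lemma~\ref{l:induce} with $M=I_{D_v}$ yields
\begin{equation} \label{e:Av}
\sigma(A_v) \leq d_v H_G-\frac{H_G}{t}\Bigl(1-\frac{1}{H_{D_v}}\Bigr).
\end{equation}
Finally, the element $z$ of Lemma~\ref{l:recip} lies in $A$. By
Lemmas~\ref{l:sub} and~\ref{l:identity},
\[
\sigma(J(A)) \leq \sum_{v \in S} \sigma(A_v)-t\,(H_G-t^\ell).
\]
Substitute~\eqref{e:JA} and~\eqref{e:Av}, multiply by $t/H_G$ and
use~\eqref{e:count}. The result is
\[
|S|\,t-1+\frac{1}{H_G} \leq
2|S|\,t-|S|+\sum_{v \in S}\frac{1}{H_{D_v}}-t^2+\frac{t^{\ell+2}}{H_G},
\]
or equivalently
\[
\sum_{v \in S}\frac{1}{H_{D_v}}-(1-t)\bigl(|S|-1-t\bigr)
\geq \frac{1-t^{\ell+2}}{H_G} .
\]
The right-hand side is positive, which proves the proposition.

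\subsection{Proof of Proposition~\ref{p:local}}

For a finite 2-group $D$ with lower central series $\gamma_i(D)$, the
theorems of Jennings and Lazard~\cite[Ch.~11, 12]{DDMS99} state that
\begin{equation} \label{e:jennings}
H_D=\prod_{n \geq 1}(1+t^n)^{a_n}, \quad \text{where} \quad
2^{a_n}=[D_{(n)}:D_{(n+1)}], \quad
D_{(n)}=\prod_{i2^j \geq n} \gamma_i(D)^{2^j}.
\end{equation}
The subgroup $D_{(2)}$ is the Frattini subgroup, and a surjection $D \to D'$
maps $D_{(n)}$ onto $D'_{(n)}$. The cyclic group of order 16 has series
$(1+t)(1+t^2)(1+t^4)(1+t^8)=\omega$.

For part~\eqref{it:tame}, let $T_{p,b}$ be obtained by adjoining a
$2^b$-th root of $p$ to the unramified extension of $\bQ_p$ of degree 16.
The latter contains the fourth roots of unity, so $T_{p,b}/\bQ_p$ is Galois.
It is tamely ramified of index $2^b$, whence $\delta=1-2^{-b}$. Its group
is $D=\langle x \rangle \rtimes \langle y \rangle$, where $x$ has order
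$2^b$, $y$ has order 16 and $yxy^{-1}=x^{\pm 1}$. Here
$D_{(2)}=\langle x^2,y^2 \rangle$ is central and $x^4=1$, so
$D_{(n)}=\langle y \rangle_{(n)}$ for $n \geq 3$.
Now~\eqref{e:jennings} gives $H_D=\omega\pi_b$.

For part~\eqref{it:wild} we use local class field theory~\cite{Serre79}.
Let $U' \subset U$ be the unramified extensions of $\bQ_2$ of degrees 2 and
16. Denote by $\cO'$, $\cO$ their rings of integers and by $\mu'$, $\mu$
their groups of roots of unity of odd order, so that
$U^\times=2^{\bZ} \times \mu \times (1+2\cO)$, and similarly for $U'$.
Let $\kappa$ be the residue field of $U$, let $\vphi$ be the Frobenius and
put $\theta=\vphi-1$. By the normal basis theorem,
$\kappa \simeq \bF_2[\theta]/(\theta^{16})$ as a module.

\smallskip
\emph{Step 1.} Let $W_m$ be the abelian extension of $U$ with norm group
\[
2^{\bZ} \times \mu \times \{1+2u : \bar{u} \in \theta^m\kappa\}.
\]
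This group is stable under $\vphi$, so $W_m$ is Galois over $\bQ_2$. The
group $C=\Gal(W_m/\bQ_2)$ is an extension of $\Gal(U/\bQ_2)$ by
$V=\kappa/\theta^m\kappa$. Let $y \in C$ lift the Artin symbol of
$2 \in \bQ_2^\times$. Then $y$ restricts to $\vphi$ on $U$. Its transfer
to $V$ is $y^{16}$, and it is also the Artin symbol of $2 \in U^\times$,
which is trivial. Thus $C=V \rtimes \langle y \rangle$ with $y$ of order 16.

For $i \geq 2$ we have $\gamma_i(C)=\theta^{i-1}V$, which is killed by 2.
Moreover, for $v \in V$,
\[
(vy^a)^{2^j}=\bigl((\vphi^a-1)^{2^j-1}v\bigr)\,y^{2^ja}
\in \theta^{2^j-1}V \cdot \langle y^{2^j} \rangle .
\]
Hence $C_{(n)}=\theta^{n-1}V \rtimes \langle y \rangle_{(n)}$ for all $n$,
and $H_C=\omega\pi_m$ by~\eqref{e:jennings}.

\smallskip
\emph{Step 2.} Let $B$ be the abelian extension of $U'$ with norm group
$2^{\bZ} \times \mu' \times (1+8\cO')$. It is Galois over $\bQ_2$, say with
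group $\Delta$, and $\Gal(B/U') \simeq (1+2\cO')/(1+8\cO')$ has order 16.
The norm group of $\bQ_2(\zeta_8)$ is $2^{\bZ} \times (1+8\bZ_2)$, so $B$
contains $U'(\zeta_8)=\bQ_2(\sqrt{-1},\sqrt{2},\sqrt{5})$. This is the
compositum of all quadratic extensions of $\bQ_2$. Therefore $\Delta_{(2)}$
is the kernel of the norm map
\[
(1+2\cO')/(1+8\cO') \to (1+2\bZ_2)/(1+8\bZ_2).
\]
The kernel has order 4, so it consists of the classes of $\pm 1$ and
$\pm 5$. These are fixed by Frobenius and have order at most 2. Thus
$\Delta_{(2)}$ is central of exponent 2, and $\Delta_{(3)}=1$.

\smallskip
\emph{Step 3.} Put $W_{m,1}=W_m(\sqrt{2})$ and $W_{m,2}=W_mB$. Both are
abelian over $U$ and Galois over $\bQ_2$. The $2^m-1$ non-trivial characters
of $W_m/U$ have conductor exponent 2.

The norm from $U$ to $U'$ maps $1+2^i\cO$ onto $1+2^i\cO'$ and induces the
trace on the successive quotients. Hence $BU/U$ has 16 characters, of which
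12 have conductor exponent 3. The remaining four are the characters of
$\kappa \simeq (1+2\cO)/(1+4\cO)$ that vanish on the kernel of the trace to
$\bF_4$. This kernel is $(\vphi^2-1)\kappa=\theta^2\kappa$, and since
$m \geq 2$, these four are characters of $W_m/U$. The character of
$U(\sqrt{-1})$ is among them, while that of $U(\sqrt{2})$ has conductor
exponent 3.

It follows that $\sqrt{-1} \in W_m$, that $W_{m,b}/U$ has degree $2^{m+b}$,
and that its characters not belonging to $W_m/U$ all have conductor
exponent 3. By the conductor-discriminant formula,
\[
\delta(W_{m,b})=\frac{2(2^m-1)+3(2^{m+b}-2^m)}{2^{m+b}}
=3-2^{-b}-2^{1-m-b}.
\]

\smallskip
\emph{Step 4.} Let $D=\Gal(W_{m,b}/\bQ_2)$ and let $Z$ be the kernel of
$D \to C$, which has order $2^b$. By~\eqref{e:jennings},
\[
H_D=H_C\prod_{n \geq 1}(1+t^n)^{z_n}, \qquad
2^{z_n}=[Z \cap D_{(n)} : Z \cap D_{(n+1)}].
\]
Since $W_{m,b}$ contains $U'(\zeta_8)$, the group $D/D_{(2)}$ has order 8.
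As $C/C_{(2)}$ has order 4, we get $z_1=1$, which settles the case $b=1$.
If $b=2$, then restriction to $B$ is injective on $Z$ and maps $D_{(3)}$ to
$\Delta_{(3)}=1$. So $Z \cap D_{(3)}=1$ and $z_2=1$. In both cases
$H_D=\omega\pi_m\pi_b$.

\subsection{Proof of Proposition~\ref{p:towers} and its corollary}

Suppose that each finite place $v \in S$ has completion $\bQ_{p_v}$. If $L$
is a finite Galois extension of $k$ inside $k_E$, then its completions above
$v$ embed in $E_v$, and the transitivity of the different gives
\begin{equation} \label{e:rd}
\rd(L)^{[k:\bQ]} \leq |\disc k| \prod_{v \in S,\ v \nmid \infty}
p_v^{\,\delta(E_v)} .
\end{equation}
The same bound holds for every number field in $k_E$, since passing to a
subfield does not increase the root discriminant.

For part~\eqref{it:complex}, the field $k$ is totally real of discriminant
$31^2$. A prime $p \neq 31$ splits completely in $k$ if
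$p^{10} \equiv 1 \pmod{31}$ and is inert otherwise. Thus 2 splits, whereas
3 and 5 are inert. The Minkowski bound is $62/9<7$, so the class group is
generated by the primes above 2 and $\Cl_S(k)$ is trivial.
We have $|S|=6$, and we take $t=0.37$. Then
\[
\omega\pi_4\pi_2=4.1216\ldots, \qquad \omega\pi_5\pi_2=4.1502\ldots,
\]
and $H_{D_v}=1+t$ at the real places. The left-hand side of~\eqref{e:crit}
is therefore less than
\[
\frac{3}{1.37}+\frac{2}{4.121}+\frac{1}{4.150}<2.9161,
\]
while the right-hand side is $0.63 \cdot 4.63=2.9169$. By
Proposition~\ref{p:GS} the tower is infinite. Since
$\delta(W_{4,2})=87/32$ and $\delta(W_{5,2})=175/64$, the
bound~\eqref{e:rd} reads
\[
\rd(L)^3 \leq 961 \cdot 2^{523/64}<277150<65.2^3 .
\]

For part~\eqref{it:real}, the primes 2, 3 and 5 split in $k$ because
$241 \equiv 1 \pmod{120}$. The class number of $k$ is odd by genus theory,
as its discriminant is prime. We have $|S|=8$, and we take $t=0.35$. Then
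\[
\omega\pi_1>2.076, \quad \omega\pi_2>2.331, \quad
\omega\pi_2^2>3.532, \quad \omega\pi_4\pi_2>3.739,
\]
and $H_{D_v}=1$ at the real places. The left-hand side of~\eqref{e:crit} is
less than
\[
2+\frac{1}{2.076}+\frac{3}{2.331}+\frac{1}{3.532}+\frac{1}{3.739}<4.3193,
\]
while the right-hand side is $0.65 \cdot 6.65=4.3225$. So the tower is
infinite, and it is totally real by construction. Since
$\delta(W_{2,2})=21/8$, the bound~\eqref{e:rd} reads
\[
\rd(L)^2 \leq 241 \cdot 2^{171/32} \cdot 3^{3/2} \cdot 5^{5/4}
<380300<616.7^2 .
\]

For part~\eqref{it:rational} we have $|S|=5$, and we take $t=1/2$. Then
$\omega\pi_1>2.999$, $\omega\pi_2>3.749$ and $\omega\pi_4\pi_1>6.723$. The
left-hand side of~\eqref{e:crit} is less than
\[
\frac{2}{3}+\frac{2}{2.999}+\frac{1}{3.749}+\frac{1}{6.723}<1.7491,
\]
while the right-hand side is $1.75$. The bound on the root discriminant
follows from~\eqref{e:rd} and $\delta(W_{4,1})=39/16$.

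It remains to deduce the corollary. In part~\eqref{it:complex} every $E_v$
contains $\sqrt{-1}$, and $k(\sqrt{-1})/k$ is unramified outside $S$, so
$\sqrt{-1} \in k_E$. The number fields between $k(\sqrt{-1})$ and $k_E$ are
totally complex and have unbounded degree, hence $\alpha_{\bC}<65.2$.
The number fields in the tower of part~\eqref{it:real} are totally real and
have unbounded degree, hence $\alpha_{\bR}<616.7$.

\end{document}
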